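\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Comp}[Thm]{Complement}
\newenvironment{Proof}{\noindent{\it Proof.}\quad}{\hfill{\bf q.e.d.}\medskip}
\newenvironment{Proofof}[1]{\noindent{\it Proof of #1.}\quad}{\hfill{\bf q.e.d.}\medskip}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\FO}{\mathfrak{O}}
\newcommand{\FP}{\mathfrak{P}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\Xb}{\overline{X}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\NS}{NS}
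\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{On $p$-adic Calabi--Eckmann threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For every prime $p$, we construct a smooth proper rigid analytic threefold over a finite unramified extension of $\BQ_p$ whose integral \'etale cohomology is that of $S^3 \times S^3$. \\

\noindent
Keywords: rigid analytic spaces, Calabi--Eckmann manifolds, logarithmic deformations, supersingular Abelian surfaces.
\end{abstract}

\noindent{\footnotesize Math.\ Subj.\ Class.\ (2020) numbers: 14G22 (14D15, 14J32).}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Calabi and Eckmann \cite{CE} showed that any product $S^a \times S^b$ of two spheres of odd dimension carries a complex structure. For $a = 1$, one finds the Hopf manifolds. For $a,b \ge 3$, one gets compact complex manifolds which are simply connected and have $b_2 = 0$. Some of the classical non-K\"ahler manifolds have counterparts among smooth proper rigid analytic spaces over a $p$-adic field. This is so for Hopf surfaces \cite{V} and Kodaira surfaces \cite{PZ}; further examples occur in \cite{HaLi}. They are obtained as quotients by infinite discrete groups, and have $b_1 \ne 0$. Others, like the Iwasawa manifolds, have no counterpart \cite{S2}: in the $p$-adic setting, the Hodge--de~Rham spectral sequence always degenerates \cite{S1}.

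The manifolds of Calabi and Eckmann with $a,b \ge 3$ appear to be of the second kind. Their construction uses the global exponential function, and they satisfy $h^{0,1} = 1$ and $b_1 = 0$, which degeneration forbids. There remains the question whether their \emph{topology} occurs in $p$-adic geometry. We know of no earlier example. \\

We shall answer this question affirmatively in the first case, that of $S^3 \times S^3$. \\

More precisely (Theorem~\ref{6main}), for every prime $p$ there is a smooth proper rigid threefold $X$ over a finite unramified extension of $\BQ_p$ such that
\[
H^j(X_{\BC_p}, \BZ_\ell) \cong H^j(S^3 \times S^3, \BZ_\ell)
\]
for all $j$ and all primes $\ell$, including $\ell = p$. Its canonical bundle is trivial, and it has no first order deformations. The prime-to-$p$ quotient of its geometric fundamental group is trivial, and for $p \ne 3$ we get infinitely many such $X$ (Complement~\ref{6comp}). By contrast, no space with strictly semistable reduction has the integral cohomology of $S^a \times S^b$ for $3 \le a < b$, or of a sphere of dimension greater than two (Corollary~\ref{7cor}). \\

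The construction runs as follows. We glue two threefolds $Y_1$ and $Y_2$ in characteristic $p$ along a common anticanonical divisor $A$, which is an Abelian surface. Both are $\BP^2$-bundles over an elliptic curve, the first one being blown up twice. For a smoothing of $Y = Y_1 \cup Y_2$ to have the desired cohomology, the divisors on $Y_1$ and $Y_2$ must cut out a lattice $L \subset \NS(A)$ of rank five. This is impossible in characteristic zero, but can be arranged when $A$ is \emph{supersingular} (Section~\ref{5}).

The logarithmic deformations of $Y$ are then obstructed. The space of obstructions is a line, and two classes in it are non-zero: the obstruction to smoothing $Y$ over $\overline{\BF}_p[t]/(t^2)$, and the obstruction to lifting $Y$ modulo $p^2$ without smoothing it. The point is that \emph{these two obstructions can be made to cancel}. One is forced to smooth and to lift at the same time, with a smoothing parameter $t$ equal to $p$ times a unit (Theorem~\ref{2main}). The main computation is that of the first obstruction (Proposition~\ref{2B}). It rests on the fact that the regular $2$-form on $A$ is a linear combination of the de~Rham classes of elements of $L$. \\

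Our tools for deforming normal crossing varieties are those of Friedman \cite{F1}, Kawamata--Namikawa \cite{KN}, K.~Kato \cite{KK} and F.~Kato \cite{KF}. Hashimoto and Sano \cite{HS} used non-projective gluings along K3 surfaces to produce non-K\"ahler complex threefolds. Conifold transitions \cite{F2} give complex structures with trivial canonical bundle on the connected sum of $m$ copies of $S^3 \times S^3$, for all $m \ge 2$ \cite{LT}. They cannot reach $m = 1$, since they start from a threefold with $b_3 \ge 2$ and increase $b_3$. Closest in spirit to our argument is the work of Cynk and van Straten \cite{CS}, who go in the opposite direction: from rigid threefolds in characteristic zero which acquire nodes modulo $p$, they obtain non-liftable ones. The behaviour of divisor classes in the de~Rham cohomology of supersingular surfaces is due to Ogus \cite{O}, and the use of crystalline cohomology to compute obstructions follows Deligne \cite{D}. Non-algebraic formal liftings also underlie Petrov's counterexamples to Hodge symmetry \cite{P}. \\

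Two questions are left open. We do not know whether the full geometric \'etale fundamental group of our threefolds is trivial, nor whether $S^n \times S^n$ occurs for odd $n \ge 5$.

\section{Notations for degenerations}
\label{1}

Fix a prime $p$, and put $k := \overline{\BF}_p$. Let $K$ be a finite extension of $\BQ_p$. For a rigid space $X$ over $K$, write $\Xb$ for its base change to $\BC_p$. An admissible formal scheme over the integers of $K$ is \emph{strictly semistable} if it is regular, and its special fibre is a reduced divisor with strict normal crossings.

For smooth projective varieties over $k$, the symbol $H^*$ stands for any of the following theories: \'etale cohomology with coefficients in $\BF_\ell$, $\ell \ne p$ (we ignore Tate twists); de~Rham cohomology; Hodge cohomology. Each of them has divisor classes, Gysin maps and Poincar\'e duality, and satisfies the K\"unneth, projective bundle and blow-up formulae. \\

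Throughout Sections~\ref{1}--\ref{3}, we fix the following data over $k$: (1)~an Abelian surface $A$; (2)~smooth connected projective threefolds $Y_1$, $Y_2$, with closed immersions $i_\nu : A \to Y_\nu$ onto anticanonical divisors; (3)~an isomorphism $\CC_1 \otimes \CC_2 \cong \CO_A$, where $\CC_\nu$ is the conormal bundle of $A$ in $Y_\nu$. Put
\[
g^j := (i_{1*}, -i_{2*}) \quad \text{and} \quad r^j := i_1^* - i_2^* \; .
\]
By (3), these maps form a complex
\begin{equation} \label{row}
H^{j-2}(A) \stackrel{g^j}{\longrightarrow} H^j(Y_1) \oplus H^j(Y_2) \stackrel{r^j}{\longrightarrow} H^j(A) \; .
\end{equation}
The complexes of indices $j$ and $6-j$ are dual to each other. Denote by $L \subset \NS(A)$ the image of $\Pic(Y_1) \oplus \Pic(Y_2)$, and by
\[
\kappa_\nu : H^0(A,\Omega^1_A) \longrightarrow H^1(A,\CC_\nu)
\]
the connecting map of the conormal sequence of $A$ in $Y_\nu$. \\

Let $Y$ be the proper scheme obtained by gluing $Y_1$ and $Y_2$ along $A$. Its dualizing sheaf is trivial on both components, hence trivial, $A$ being connected. By (3), $Y$ is $d$-semistable. It therefore has a log structure of semistable type, smooth over the standard log point \cite{KN}, \cite[Sect.~11]{KF}. Write $\Omega^\bullet_{\log}$ for the relative log de~Rham complex, and $T$ for the dual of the vector bundle $\Omega^1_{\log}$. There are exact sequences of complexes
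\begin{gather}
0 \longrightarrow \widetilde{\Omega}^\bullet \longrightarrow \Omega^\bullet_{Y_1} \oplus \Omega^\bullet_{Y_2} \longrightarrow \Omega^\bullet_A \longrightarrow 0 \; , \label{MV} \\
0 \longrightarrow \widetilde{\Omega}^\bullet \longrightarrow \Omega^\bullet_{\log} \longrightarrow \Omega^\bullet_A[-1] \longrightarrow 0 \; . \label{res}
\end{gather}
The first defines $\widetilde{\Omega}^\bullet$, and the second is given by the residue. The restriction of $\Omega^\bullet_{\log}$ to $Y_\nu$ is $\Omega^\bullet_{Y_\nu}(\log A)$, and the residues on the two sides are opposite. Hence the connecting maps of \eqref{res}, followed by restriction to $Y_1 \amalg Y_2$, are the $g^j$, up to sign.

Let $R$ be an Artinian local ring with residue field $k$, and $t$ an element of its maximal ideal. A \emph{lifting of $Y$ to $(R,t)$} is a log smooth lifting over $R$, the log structure on $R$ being given by $1 \mapsto t$. We use the following facts \cite[Prop.~3.14]{KK}. A lifting is \'etale locally isomorphic to the spectrum of
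\[
R[z_1,z_2,z_3,z_4]/(z_1z_2 - t) \; .
\]
If $(R',t') \to (R,t)$ is a surjection whose kernel $J$ is killed by the maximal ideal, then the obstruction to extending a lifting from $R$ to $R'$ is an element of $H^2(Y,T) \otimes J$, functorial in the surjection. The same holds over any subfield of $k$ over which the log scheme $Y$ is defined. \\

We recall the weight spectral sequence (cmp.\ \cite{RZ}) in the form we need.

\begin{Prop} \label{1A}
Let $H^*_{\lim}$ denote either $H^*(Y,\Omega^\bullet_{\log})$, or $H^*(\Xb,\BF_\ell)$, where $\ell \ne p$, and $X$ is the generic fibre of a strictly semistable formal scheme with geometric special fibre $Y$. There is a spectral sequence converging to $H^*_{\lim}$, whose $E_1$-term has as rows the complexes \eqref{row} in de~Rham, resp.\ \'etale cohomology. The three terms of \eqref{row} have total degrees $j-1$, $j$ and $j+1$.
\end{Prop}

\begin{Proof}
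In the first case, use \eqref{MV} and \eqref{res}. In the second, $H^*_{\lim}$ is the cohomology of the complex $\Psi$ of nearby cycles on $Y$. Its formation is local for the \'etale topology, and agrees with the algebraic one for the completion of a scheme \cite{B}. It can thus be computed on the model $z_1z_2 = \pi$, with $\pi$ a uniformizer. We get an exact triangle
\[
\BF_{\ell,Y} \longrightarrow \Psi \longrightarrow \BF_{\ell,A}[-1] \longrightarrow \BF_{\ell,Y}[1] \; .
\]
Restriction to $Y_\nu - A$ maps it to the Gysin triangle of $A \subset Y_\nu$. The signs for $\nu = 1,2$ are opposite, as are the Kummer classes of $z_1$ and $z_2$. Combine this with the Mayer--Vietoris resolution of $\BF_{\ell,Y}$.
\end{Proof}

\section{Smoothing in mixed characteristic}
\label{2}

We impose four conditions on the data (1)--(3).
\begin{itemize}
\item[$(\alpha)$] In each of our theories, $H^j(Y_1) \oplus H^j(Y_2)$ has dimension $4$, $6$, $8$ for $j = 1,2,3$, and is spanned by divisor classes for $j = 2$. The map $r^1$ is bijective, and $g^2$ and $g^3$ are injective.
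\item[$(\beta)$] In \'etale and in de~Rham cohomology, $r^2$ has rank five.
\item[$(\gamma)$] There are $\omega_1,\omega_2 \in H^0(A,\Omega^1_A)$ with $\kappa_1(\omega_1) = 0$ and $\kappa_2(\omega_2) = 0$, such that $\kappa_1(\omega_2) \cup \kappa_2(\omega_1) \in H^2(A,\CO_A)$ is non-zero.
\item[$(\delta)$] There is no Abelian scheme over $W_2(k)$ lifting $A$, to which the restrictions of all line bundles on $Y_1$ and $Y_2$ extend.
\end{itemize}
They suffice to smooth $Y$:

\begin{Thm} \label{2main}
Assume $(\alpha)$--$(\delta)$. Then there are a finite field $k_0 \subset k$ and a proper strictly semistable formal scheme $\FX$ over $W(k_0)$ with geometric special fibre $Y$.
\end{Thm}

Divisor classes lie in the step $\Fil^1$ of the Hodge filtration of $H^2_{dR}(A)$, which has dimension five. So $(\alpha)$ and $(\beta)$ imply that in de~Rham cohomology,
\begin{equation} \label{fil}
\operatorname{im} r^2 = \Fil^1 H^2_{dR}(A) \; .
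\end{equation}
Both preparatory results rely on this equality.

\begin{Lemma} \label{2A}
(a)~The groups $H^2(Y_\nu,\CO)$, $H^1(Y,\CO)$ and $H^2(Y,\CO)$ vanish. \\
(b)~$H^2(Y,T)$ has dimension one.
\end{Lemma}

\begin{Proof}
We use $(\alpha)$ in Hodge cohomology. Since $H^2(Y_\nu)$ is spanned by divisor classes, it equals $H^1(Y_\nu,\Omega^1)$. The rest of (a) follows from the Mayer--Vietoris sequence and the bijectivity of $r^1$.

By Serre duality, $H^2(Y,T)$ is dual to $H^1(Y,\Omega^1_{\log})$. As $r^1$ is bijective, \eqref{MV} identifies $H^1(\widetilde{\Omega}^1)$ with the kernel of
\[
H^1(Y_1,\Omega^1) \oplus H^1(Y_2,\Omega^1) \longrightarrow H^1(A,\Omega^1) \; .
\]
This map is onto by \eqref{fil}, so its kernel has dimension $6 - 4 = 2$. From \eqref{res}, we get the exact sequence
\[
H^0(\CO_A) \to H^1(\widetilde{\Omega}^1) \to H^1(\Omega^1_{\log}) \to H^1(\CO_A) \to H^2(\widetilde{\Omega}^1) \; .
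\]
The outer maps are injective because $g^2$ and $g^3$ are.
\end{Proof}

\begin{Prop} \label{2B}
There is no lifting of $Y$ to $(k[t]/(t^2), t)$.
\end{Prop}

\begin{Proof}
Let $Y'$ be one. As a $k$-scheme, it is \'etale locally given by $z_1^2z_2^2 = 0$, with $t = z_1z_2$, and with $Y_\nu$ defined by $z_\nu = 0$. Let $Y'_\nu \subset Y'$ be defined by the square of the ideal of $Y_\nu$, and put $A' := Y'_1 \cap Y'_2$. We have the exact sequence
\begin{equation} \label{MV2}
0 \longrightarrow \CO_{Y'} \longrightarrow \CO_{Y'_1} \oplus \CO_{Y'_2} \longrightarrow \CO_{A'} \longrightarrow 0 \; .
\end{equation}
Denote by $\partial : H^2(\CO_{A'}) \to H^3(\CO_{Y'})$ its connecting map. Locally, $A'$ is given by $z_1^2 = z_2^2 = 0$. The ideal $I = (z_1,z_2)$ of $A$ in $A'$ thus satisfies
\[
I/I^2 = \CC_1 \oplus \CC_2 \; , \quad I^2 = t\,\CO_{A'} \cong \CO_A \; , \quad I^3 = 0 \; .
\]
Multiplication induces an isomorphism $\CC_1 \otimes \CC_2 \cong I^2$, which agrees with (3) up to a non-zero constant.

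The ideal of $Y_\nu$ in $Y'_\nu$ has square zero. Give it the divided powers which vanish in degrees $\ge 2$. Define divided powers on $I$ by
\[
(a_1 + a_2)^{[2]} := a_1a_2 \quad \text{for } a_\nu \in (z_\nu) \; ,
\]
and by zero in degrees $\ge 3$. They are well defined since $I$ kills $(z_1) \cap (z_2)$, and they are compatible with both inclusions $A' \subset Y'_\nu$.

If $Z \subset Z'$ is a divided power thickening of a smooth $k$-scheme, then evaluation of crystalline cohomology on $Z'$ gives a ring homomorphism
\[
\ev : H^*_{dR}(Z) = H^*_{cris}(Z/k) \longrightarrow H^*(Z',\CO_{Z'}) \; ,
\]
functorial in the thickening. It refines to a map from $H^*(Z,\Omega_Z^{\ge 1})$ to the cohomology of the ideal of $Z$ \cite[Sects.~5 and 7]{BO}. We compute $\partial \ev(\omega_1 \cup \omega_2)$ in two ways.

By \eqref{fil}, the class $\omega_1 \cup \omega_2 \in \Fil^2 \subset \Fil^1$ comes from $H^2_{dR}(Y_1) \oplus H^2_{dR}(Y_2)$. Hence $\ev(\omega_1 \cup \omega_2)$ comes from $H^2(\CO_{Y'_1}) \oplus H^2(\CO_{Y'_2})$, and is killed by $\partial$.

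On the other hand, any $\omega \in H^0(A,\Omega^1)$ is closed, and yields a class in $H^1(A,I)$. Modulo $I^2$, it is represented, up to sign, by the cocycle obtained by applying $\omega$ to the differences of local retractions $A' \to A$. These differences represent the extension classes of the two conormal sequences. So the image in $H^1(A,I/I^2)$ is $\pm(\kappa_1(\omega),\kappa_2(\omega))$. Since $I^3 = 0$, the product $I \times I \to I^2$ factors through $I/I^2$. Condition $(\gamma)$ now shows that
\[
\ev(\omega_1 \cup \omega_2) = t\,\eta \quad \text{with} \quad 0 \ne \eta \in H^2(A,\CO_A) \; .
\]
Multiplication by $t$ maps the Mayer--Vietoris sequence of $\CO_Y$ to \eqref{MV2}. Therefore $\partial(t\eta)$ is the image of $\eta$ under
\[
H^2(\CO_A) \longrightarrow H^3(\CO_Y) \stackrel{t}{\longrightarrow} H^3(\CO_{Y'}) \; .
\]
The first map is injective as $H^2(\CO_{Y_\nu}) = 0$, and the second as $H^2(\CO_Y) = 0$. Thus $\partial(t\eta) \ne 0$, a contradiction.
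\end{Proof}

\begin{Proofof}{Theorem~\ref{2main}}
Descend the data and the log structure to a finite field $k_0$, and write $W_n := W_n(k_0)$. Let $o \in H^2(Y,T)$ be the obstruction to lifting $Y$ to $(k_0[\tau]/(\tau^2),\tau)$. By Lemma~\ref{2A} and Proposition~\ref{2B}, it is a basis.

We construct compatible liftings to $(W_n,t_n)$, for suitable $t_n \in pW_n$, starting from $Y$ and $t_1 = 0$. Given the $n$-th one, choose $t' \in W_{n+1}$ over $t_n$, and consider the surjection
\[
\bigl( W_{n+1}[\tau]/(\tau^2,p\tau), \, t' + \tau \bigr) \longrightarrow (W_n,t_n) \; .
\]
Its kernel has the $k_0$-basis $p^n$, $\tau$. Functoriality under reduction modulo $p$ shows that the obstruction has the form $o' \otimes p^n + o \otimes \tau$. For $c \in k_0$, apply the map $\tau \mapsto cp^n$. The obstruction to extending to $(W_{n+1}, t' + cp^n)$ is then $(o' + c\,o) \otimes p^n$. It vanishes for a suitable $c$.

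In the limit, we get a proper flat formal scheme $\FX$ over $W(k_0)$. Suppose that $t_2 = 0$. Then $\FX \otimes W_2(k)$ is locally given by $z_1z_2 = 0$. It is thus the union of smooth liftings of $Y_1$ and $Y_2$, which meet in a smooth lifting of $A$. The latter is an Abelian scheme, once we lift the origin \cite[Thm.~6.14]{MFK}. All line bundles on $Y_\nu$ extend, since $H^2(Y_\nu,\CO) = 0$. This contradicts $(\delta)$. Hence $t_2$ is $p$ times a unit, and the local equation $z_1z_2 = t_2$ modulo $p^2$ shows that $\FX$ is regular.
\end{Proofof}

\section{The generic fibre}
\label{3}

We keep $(\alpha)$--$(\delta)$. Let $X$ be the generic fibre of the formal scheme $\FX$ from Theorem~\ref{2main}. It is a smooth, proper and geometrically connected rigid threefold. Write $h^{a,b} := \dim H^b(X,\Omega^a_X)$.

Two results from $p$-adic Hodge theory will be needed. The first is the Hodge--Tate decomposition \cite[Cor.~1.8]{S1}. For any smooth proper rigid space over a $p$-adic field, it gives
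\begin{equation} \label{HT}
\dim H^j(\Xb,\BQ_p) = \sum_{a+b=j} h^{a,b} \; .
\end{equation}
The second is the inequality
\begin{equation} \label{CK}
\dim_{\BF_p} H^j(\Xb,\BF_p) \le \dim_k H^j(Y,\Omega^\bullet_{\log}) \; ,
\end{equation}
valid for any proper semistable formal scheme \cite[Sect.~7]{CK}.

\begin{Thm} \label{3main}
(a)~For every prime $\ell$, the module $H^j(\Xb,\BZ_\ell)$ is free, of rank $1,0,0,2,0,0,1$ for $j = 0,\ldots,6$. \\
(b)~$\Omega^3_X$ is trivial. We have $h^{0,0} = h^{3,0} = h^{0,3} = h^{3,3} = 1$, and all other Hodge numbers vanish. In particular, $H^1(X,T_X) = 0$.
\end{Thm}

\begin{Proof}
Consider the complexes \eqref{row} in \'etale or de~Rham cohomology. For $j = 0$, the homology is a line, sitting in the middle. For $j = 1$, there is none. For $j = 2$, the dimensions are $1,6,6$, the first map is injective, and the second has rank five. So the homology is a line, sitting on the right. For $j = 3$, the dimensions are $4,8,4$, and $g^3$ is injective. By duality $r^3$ is surjective, and the complex is exact. The remaining complexes are dual to these. The $E_2$-term of Proposition~\ref{1A} thus consists of four lines, of total degrees $0,3,3,6$. Hence
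\[
\dim H^j_{\lim} = 1,0,0,2,0,0,1 \quad \text{for} \quad j = 0,\ldots,6 \; .
\]

As $H^1(Y,\CO) = 0$, a trivialization of the dualizing sheaf lifts from the special fibre to $\FX$. So $\Omega^3_X$ is trivial. As $H^2(Y,\CO) = 0$ and $\dim H^3(Y,\CO) = 1$, the module $H^3(\FX,\CO)$ is free of rank one. The four Hodge numbers listed in (b) are therefore equal to one. By \eqref{HT} and \eqref{CK}, there are no others, and $H^j(\Xb,\BF_p)$ has the same dimension as $H^j_{\lim}$.

For every $\ell$, then, $H^*(\Xb,\BF_\ell)$ has the stated dimensions. In particular it is never non-zero in two consecutive degrees. This excludes torsion in the finitely generated modules $H^j(\Xb,\BZ_\ell)$, and proves (a). Finally, $T_X \cong \Omega^2_X$.
\end{Proof}

\begin{Comp} \label{3comp}
Assume that $L$ is a direct summand of rank five of $\NS(A)$, with discriminant $\disc L \ne 0$. Let $\ell \ne p$, and let $K'$ be a finite extension of the base field, of ramification index $e$. Then the co-invariants of $H^3(\Xb,\BZ_\ell)$ under the inertia group of $K'$ are isomorphic to $\BZ_\ell \oplus \BZ_\ell/(e \disc L)$.
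\end{Comp}

\begin{Proof}
With coefficients in $\BZ_\ell$, the above computation gives an exact sequence
\[
0 \longrightarrow H^2(A,\BZ_\ell)/L_\ell \longrightarrow H^3(\Xb,\BZ_\ell) \longrightarrow L_\ell^\perp \longrightarrow 0 \; ,
\]
where $L_\ell := L \otimes \BZ_\ell$. The spectral sequence comes from a filtration of the perverse sheaf $\Psi[3]$ with three graded pieces, the outer ones being $\BZ_{\ell,A}[2]$. Inertia acts through its quotient $\BZ_\ell(1)$. If $\sigma$ generates the latter, then $\sigma - 1$ factors through an isomorphism from the top piece to the bottom piece. Indeed, these statements on perverse sheaves are local, and known for schemes \cite{RZ}, \cite[Sect.~2]{Sa}. So up to a unit, $\sigma - 1$ acts on $H^3$ through the natural map $L_\ell^\perp \to H^2(A,\BZ_\ell)/L_\ell$. Its cokernel is $\BZ_\ell/(\disc L)$, since $H^2(A,\BZ_\ell)$ is unimodular. Over $K'$, replace $\sigma - 1$ by $\sigma^e - 1 = e(\sigma - 1)$.
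\end{Proof}

\section{Notations for supersingular surfaces}
\label{4}

Let $E$ be a supersingular elliptic curve over $k$. The ring $\FO := \End(E)$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. Write $\bar{a}$, $\Tr a$ and $\Nm a$ for conjugate, reduced trace and reduced norm. For $\ell \ne p$, we have $\FO \otimes \BZ_\ell \cong M_2(\BZ_\ell)$. Let $\FP$ be the two-sided ideal of elements whose norm is divisible by $p$. Then $\FP^2 = p\FO$, $\Tr \FP \subset p\BZ$, and $\FO/\FP \cong \BF_{p^2}$.

From now on, $A := E \times E$, with projections $x$ and $y$. For a homomorphism $u : A \to E$, write $[u]$ for the pull-back of the origin. The product polarization identifies $\NS(A)$ with the Hermitian matrices in $\End(A) = M_2(\FO)$. Denote by $(m,n;a)$ the one with diagonal entries $m,n$ and upper right entry $a$. Then
\[
[ax + a'y] = (\Nm a, \Nm a'; \bar{a}a') \; ,
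\]
\[
(m,n;a) \cdot (m',n';a') = mn' + m'n - \Tr(a\bar{a}') \; .
\]
A primitive class $(m,n;a)$ with $mn = \Nm a$ and $m > 0$ is the class of an elliptic curve in $A$ \cite{Ka}. \\

The following is an elementary instance of the results of \cite{O}.

\begin{Lemma} \label{4A}
Let $L_0 \subset \FO$ be a direct summand of rank three, which contains $1$ and maps onto $\FO/\FP$. Put $L := \{ (m,n;a) \mid a \in L_0 \}$. \\
(a)~$L$ spans a subspace of dimension five in $H^2(A,\BF_\ell)$, for all $\ell \ne p$, and in $H^2_{dR}(A)$. \\
(b)~There is no Abelian scheme $\mathcal{A}$ over $W_2(k)$ lifting $A$, such that every class in $L$ comes from a line bundle on $\mathcal{A}$.
\end{Lemma}

\begin{Proof}
Choose $\zeta \in L_0$ whose image in $\FO/\FP$ is not in $\BF_p$. For reasons of dimension, there is also an element $\varpi \in L_0 \cap \FP$ not in $p\FO$.

(a)~The \'etale case holds since $L$ is a direct summand of $\NS(A)$, and $\NS(A)/\ell$ injects into $H^2(A,\BF_\ell)$. In de~Rham cohomology, $[x]$ and $[y]$ span the two outer K\"unneth components. It remains to see that $1$, $\zeta$ and $\varpi$ are linearly independent in $\End H^1_{dR}(E)$. The eigenvalues of $\zeta$ are distinct. The action of $\varpi$ is nilpotent. It is non-zero because $H^1_{dR}(E)$ is the Dieudonn\'e module of $E[p]$, which is not killed by $\varpi$. Independence follows.

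(b)~The principal polarization $[x] + [y]$ would lift, and so $\End(\mathcal{A}) \subset M_2(\FO)$ would contain $L$. It would then contain the matrix unit $e_{11}$, and
\[
e_{11}(ae_{12} + \bar{a}e_{21})(e_{12} + e_{21}) = ae_{11} \quad \text{for all } a \in L_0 \; .
\]
The module $e_{11}\operatorname{Lie}\mathcal{A}$ is free of rank one over $W_2(k)$. We thus get a homomorphism to $W_2(k)$ from the ring generated by $L_0$. It kills $q := \zeta\varpi - \varpi\zeta$. Now $q \equiv (\zeta - \zeta^p)\varpi$ modulo $\FP^2$, and $\Tr q = 0$. So $q^2 = -\Nm q$ is an integer divisible exactly once by $p$. It is not zero in $W_2(k)$.
\end{Proof}

\section{A relation in the N\'eron--Severi group}
\label{5}

Given $b \in \FO$, put $u_1 := x + 3y$ and $u_2 := 3x + by$, and define
\[
N_1 := [u_1] = (1,9;3) \; , \quad N_2 := [u_2] = (9,\Nm b;3b) \; .
\]
Thus, $N_1 \cdot N_2 = \Nm(b - 9)$. These will be the classes of the normal bundles of $A$ in two $\BP^2$-bundles. To get datum (3), we have to cancel their sum by blowing up.

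\begin{Prop} \label{5A}
There are $b \in \FO$ and elliptic curves $C_1,C_2 \subset A$ such that: \\
(a)~$C_1 + C_2 = N_1 + N_2$ in $\NS(A)$; \\
(b)~$N_1 \cdot N_2$ is prime to $p$ and to $N_1 \cdot C_1$; \\
(c)~if $c$ is the upper right entry of the class of $C_1$, then $1,b,c$ form a basis of a direct summand $L_0$ of $\FO$ which maps onto $\FO/\FP$. \\
For $p \ne 3$, infinitely many $L_0$ occur in this way.
\end{Prop}

\begin{Proof}
First let $p \ne 3$. For $r \ge 2$, a vector in $(\BZ/m)^r$ which is non-zero modulo each prime factor of $m$ has infinitely many primitive lifts to $\BZ^r$. We use this twice.

Choose $v \in \FO$ whose class in $\FO/\BZ$ is primitive, and congruent to that of $e_{11}$ modulo $9$ and to that of an element of odd trace modulo $2$. Subtracting an integer, we get $\Tr v = 1$. Then $v \equiv e_{11}$ modulo $9$, so $9$ divides $\Nm v$. Also $p$ does not divide $\Nm v$, since $\Tr \FP \subset p\BZ$.

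For each prime $\ell$ dividing $\Nm v$, the element $v$ is an idempotent of rank one in $\FO/\ell$. Identify $\FO/\ell$ with $M_2(\BF_\ell)$ in such a way that $v = e_{11}$. Fix $w_0 \in \FO/p$ outside of two proper subspaces: the span of $1$ and $v$, and the pre-image of $\BF_p \subset \FO/\FP$. Choose a primitive vector of $\FO/(\BZ + \BZ v) \cong \BZ^2$ congruent to $e_{12} + e_{21}$ modulo each of these $\ell$, and to $w_0$ modulo $p$. There are infinitely many choices. Represent it by $w \in \FO$ with $w \equiv w_0$ modulo $p$. As $\Tr v = 1$, we may add an integer to $w$ so that
\begin{equation} \label{lin}
3\Tr(v\bar{w}) = -10\Nm v \; .
\end{equation}
The image of $w$ in $\FO/\FP$ still lies outside $\BF_p$. In particular, $p$ does not divide $\Nm w$. Modulo a prime $\ell$ dividing $\Nm v$, the lower right entry of $w$ is $\Tr(v\bar{w})$. It is zero by \eqref{lin}, even for $\ell = 3$. Hence $\Nm w \equiv -1$ modulo $\ell$.

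Put $b := 9 + w$ and $c := 3 - v$, and let $C_1$ be the kernel of $x + cy$. Then $N_1 \cdot N_2 = \Nm w$ and $N_1 \cdot C_1 = \Nm v$, and $L_0$ is spanned by $1,v,w$. This gives (b) and (c). The class
\[
N_1 + N_2 - C_1 = (9, \, 9 + \Nm b - \Nm c; \, v + 3b)
\]
is primitive because $v \notin 3\FO$. It is that of an elliptic curve $C_2$, since
\[
9(9 + \Nm b - \Nm c) - \Nm(v + 3b) = -10\Nm v - 3\Tr(v\bar{w}) = 0 \; .
\]

Now let $p = 3$. Then $\FO = \BZ[\mu] \oplus \BZ[\mu]i$, with $\mu^2 + \mu + 1 = 0$, $i^2 = -1$ and $i\mu = \bar{\mu}i$. Take $b := 15 + \mu + (3 + \mu)i$, of norm $218$, and the primitive classes
\[
C_1 := (2,25;7+i) \; , \quad C_2 := (8,202;41 + 3\mu + (8 + 3\mu)i) \; .
\]
Their last entries have norms $50$ and $1616$, so they are classes of elliptic curves. They satisfy (a). We have $N_1 \cdot N_2 = 38$ and $N_1 \cdot C_1 = 1$. The lattice $L_0$ is spanned by $1$, $i$ and $\mu + \mu i$, and $i$ generates the field $\FO/\FP$.
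\end{Proof}

\section{Calabi--Eckmann threefolds}
\label{6}

We can now prove the result announced in the introduction.

\begin{Thm} \label{6main}
Let $p$ be any prime. There is a smooth proper rigid analytic threefold $X$ over a finite unramified extension of $\BQ_p$, with strictly semistable reduction, such that
\[
H^j(\Xb,\BZ_\ell) \cong H^j(S^3 \times S^3,\BZ_\ell)
\]
for all $j$ and all primes $\ell$. Its canonical bundle is trivial, and $H^1(X,T_X) = 0$.
\end{Thm}

\begin{Proof}
By Theorems~\ref{2main} and \ref{3main}, it suffices to produce data (1)--(3) satisfying $(\alpha)$--$(\delta)$. Take $A = E \times E$, and $b$, $C_1$, $C_2$ as in Proposition~\ref{5A}. Put $d := N_1 \cdot N_2$.

\emph{The projective bundles.} Write $\pi_1 := x$ and $\pi_2 := y$, and consider the divisors
\[
\Theta_1 := [x + y] + 2[y] = (1,3;1) \; , \quad \Theta_2 := [x + by] + 2[x] = (3,\Nm b;b) \; .
\]
The divisor $\Theta_\nu$ has degree three on the fibres of $\pi_\nu$. So $V_\nu := \pi_{\nu*}\CO(\Theta_\nu)$ is a vector bundle on $E$ of rank three and degree $\Theta_\nu^2/2$, and $A$ embeds into $P_\nu := \BP(V_\nu)$ as a family of plane cubics. The line bundle $\omega_{P_\nu}(A)$ is trivial on the fibres, hence comes from $E$. It is trivial on $A$, and $\pi_\nu$ has a section. So $A$ is anticanonical in $P_\nu$. Its normal bundle is
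\[
\CN_\nu = \CO(3\Theta_\nu) \otimes \pi_\nu^*(\det V_\nu)^{-1} \; .
\]
As $\deg V_1 = 2$ and $\deg V_2 = 2\Nm b$, the class of $\CN_\nu$ is $N_\nu$.

\emph{The cup product.} Let $\omega_\nu$ be the pull-back under $\pi_\nu$ of a non-zero $1$-form on $E$. Let $\kappa'_\nu$ be the connecting map of the conormal sequence of $A$ in $P_\nu$. We have $\kappa'_\nu(\omega_\nu) = 0$, since $\omega_\nu$ extends to $P_\nu$. If $\kappa'_1(\omega_2)$ were zero, then restriction to a fibre $F$ of $\pi_1$ would give a non-zero section of $\Omega^1_{\BP^2}|_F \subset \CO_F(-1)^3$. Hence $\kappa'_1(\omega_2) \ne 0$, and likewise $\kappa'_2(\omega_1) \ne 0$. Put $\CM := \CN_1 \otimes \CN_2$. We claim that
\[
\eta' := \kappa'_1(\omega_2) \cup \kappa'_2(\omega_1) \in H^2(A,\CM^{-1})
\]
is non-zero. The isogeny $(u_1,u_2) : A \to E \times E$ has degree $d$. Let $\varphi : E \times E \to A$ be the isogeny with $(u_1,u_2) \circ \varphi = d$. Its degree is prime to $p$, so $\varphi^*$ is injective on the cohomology of line bundles. The class of $\varphi^*\CN_\nu$ is a positive multiple of a fibre of the $\nu$-th projection. This bundle is thus the exterior product of a bundle of positive degree on the $\nu$-th factor with one of degree zero on the other. The latter is trivial, since $H^1(\varphi^*\CN_\nu^{-1}) \ne 0$. Hence all of $H^1(\varphi^*\CN_\nu^{-1})$ comes from the $\nu$-th factor, and the claim follows from the K\"unneth formula.

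\emph{The centres.} The bundle $\CM$ is ample, with $\dim H^0(A,\CM) = d$. By Proposition~\ref{5A}~(a), some translate of $C_1 + C_2$ is the divisor of a section of $\CM$. The theta group of $\CM$ is a non-degenerate central extension of a group of order $d^2$, which is prime to $p$ \cite[Sect.~23]{M}. Its action on the $d$-dimensional space $H^0(A,\CM)$ is therefore irreducible. So this space is spanned by sections whose divisors are translates of $C_1 + C_2$. By Serre duality, one of them, say $s$, satisfies
\[
s \cdot \eta' \ne 0 \quad \text{in } H^2(A,\CO_A) \; .
\]
Replace $C_1$ and $C_2$ by the corresponding translates.

\emph{The data.} Blow up $P_1$ along $C_1$. The strict transform of $A$ is isomorphic to $A$. Blow up the curve $C_2$ lying on it, and call the result $Y_1$. Put $Y_2 := P_2$. The strict transform of $A$ in $Y_1$ is again anticanonical and isomorphic to $A$. Its conormal bundle is $\CC_1 = \CN_1^{-1}(C_1 + C_2)$, which $s$ identifies with $\CN_2 = \CC_2^{-1}$. This gives (1)--(3).

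\emph{Conditions $(\beta)$--$(\delta)$.} Functoriality of the conormal sequence gives $\kappa_1 = s \cdot \kappa'_1$ and $\kappa_2 = \kappa'_2$. Hence $(\gamma)$ holds by the choice of $s$. The lattice $L$ is spanned by $[x]$, $[y]$, $\Theta_1$, $\Theta_2$, $C_1$ and $C_2$. The last generator is redundant by Proposition~\ref{5A}~(a). So $L$ is the lattice attached to $L_0$ in Lemma~\ref{4A}, which gives $(\beta)$ and $(\delta)$.

\emph{Condition $(\alpha)$.} The projective bundle and blow-up formulae show that in degrees $1,2,3$, the cohomology of $Y_1$ has dimensions $2,4,6$, and that of $Y_2$ has dimensions $2,2,2$. They also show that $H^2(Y_\nu)$ is spanned by divisor classes, and that $H^1(Y_\nu) = H^1(E)$. So $r^1$ is bijective. The divisor $A \subset Y_1$ has degree one on a fibre of the last exceptional divisor, hence $g^2$ is injective.

Finally, let $\xi = x^*\theta_1 + y^*\theta_2 \in H^1(A)$ be killed by $g^3$. For $\theta \in H^1(E)$, the class $\Theta_\nu \cup \pi_\nu^*\theta$ extends to $Y_\nu$, and is therefore orthogonal to $\xi$. The divisor $\Theta_1$ is the sum of the curve $z \mapsto (z,-z)$ and twice the curve $z \mapsto (z,0)$. Similarly, $\Theta_2$ is the sum of $z \mapsto (-bz,z)$ and twice $z \mapsto (0,z)$. We obtain
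\[
3\theta_1 - \theta_2 = 0 \quad \text{and} \quad 3\theta_2 - b^*\theta_1 = 0 \; .
\]
Thus $\xi = u_1^*\theta_1$ and $(b - 9)^*\theta_1 = 0$, whence $d\,\theta_1 = 0$. The Gysin image of $\xi$ in the first blow-up of $P_1$ vanishes as well. There, the exceptional divisor meets $A$ transversally along a section over $C_1$. Restricting to it and pushing down to $C_1$, we get $\xi|_{C_1} = 0$. The degree of $u_1$ on $C_1$ is $N_1 \cdot C_1$, so this integer also kills $\theta_1$. By Proposition~\ref{5A}~(b), $\xi = 0$.
\end{Proof}

\begin{Comp} \label{6comp}
(a)~For the threefolds just constructed, $\pi_1^{et}(\Xb)$ has no non-trivial finite quotient of order prime to $p$. \\
(b)~For $p \ne 3$, infinitely many of them remain pairwise non-isomorphic over all finite extensions of their base fields.
\end{Comp}

\begin{Proof}
(a)~Let $G$ be a group of order prime to $p$. A $G$-torsor on $\Xb$ is defined over a finite extension $K'$ of $W(k)[1/p]$. The base change of $\FX$ to the integers of $K'$ is log regular. By log purity \cite[Thm.~3.3]{Mo}, applied to its affine pieces, the torsor extends to a Kummer \'etale one. Adjoin to $K'$ a $|G|$-th root of a uniformizer. The torsor then becomes \'etale away from $A$. \'Etale locally along $A$, each of its components is obtained by extracting $m$-th roots of $z_1$ and $z_2$, where $m$ is constant along $A$.

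A fibre of the last exceptional divisor of $Y_1$ is a projective line meeting $A$ transversally in one point. The affine line has no non-trivial tame covers, so $m = 1$, and the torsor is \'etale. By van Kampen's theorem, $\pi_1(Y)$ is the push-out of the two projections $\pi_1(E) \times \pi_1(E) \to \pi_1(E)$. This group is trivial, and so is the torsor.

(b)~For the form $\Tr(a\bar{a}')$, the lattice $\FO$ has discriminant $p^2$ and dual $\FP^{-1}$. Write $L_0$ as the orthogonal of a primitive $\lambda \in \FP^{-1}$. Then $|\disc L| = 2p^2\Nm\lambda$. If $\lambda$ were in $\FO$, then $L_0/p$ would contain $\FP/p\FO$, and could not map onto $\FO/\FP$. So $\Nm\lambda$ has $p$-adic valuation $-1$. As infinitely many $L_0$ occur, and the norm is definite, the prime-to-$p$ part of $\disc L$ is unbounded. Now use Complement~\ref{3comp}.
\end{Proof}

\section{Other products of spheres}
\label{7}

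The triviality of the canonical bundle in Theorem~\ref{6main} is forced by the cohomology. This follows from the work of Hartl and L\"utkebohmert \cite{HL} (see also \cite[Sect.~2]{HaLi}). They show that after a finite extension, a smooth proper geometrically connected rigid space with a strictly semistable model has a Picard variety. Its neutral component is an extension of an abeloid variety by a torus, and its group of geometric components is finitely generated.

\begin{Prop} \label{7A}
Let $X$ be smooth, proper and geometrically connected of dimension $n \ge 1$ over a finite extension $K$ of $\BQ_p$, with a strictly semistable model. Assume that $H^1(\Xb,\BF_\ell) = H^2(\Xb,\BF_\ell) = 0$ for all primes $\ell$. Then every line bundle on $X$ is trivial, and $\dim H^n(\Xb,\BQ_p) \ge 2$.
\end{Prop}

\begin{Proof}
Let $\Pi$ be the direct limit of the $\Pic(X_{K'})$, for $K'$ finite over $K$. By the Kummer sequence, $\Pi$ is torsion free and divisible. Having no torsion points, the neutral component of the Picard variety is trivial. So $\Pi$ is finitely generated and divisible, hence zero. By Hilbert's Theorem~90, $\Pic(X) = 0$. In particular $h^{n,0} = 1$, and $h^{0,n} = 1$ by Serre duality. Conclude by \eqref{HT}.
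\end{Proof}

In particular, the threefolds of Theorem~\ref{6main} contain no surfaces, and have no non-constant meromorphic functions.

\begin{Cor} \label{7cor}
Let $M$ be a sphere $S^{2n}$ with $n \ge 2$, or a product $S^a \times S^b$ with $3 \le a < b$. No smooth proper rigid space over a finite extension of $\BQ_p$ with a strictly semistable model has the $\BZ_\ell$-cohomology of $M$ for all primes $\ell$.
\end{Cor}

\begin{Proof}
The cohomology of $M$ is torsion free. It vanishes in degrees one and two, and in the middle degree.
\end{Proof}

\end{document}
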